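# Automorphisms and isomorphisms of Schubert varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mihai computed the automorphism groups of the odd symplectic Grassmannians, a family of smooth Schubert varieties. We determine the full automorphism group of every Schubert variety, smooth or singular, in every flag variety $G/P$ of a complex semisimple group. The identity component comes from the simply laced unfolding of $G$. The component group is the symmetry group of an explicit finite coloured graph. This graph is also a complete isomorphism invariant, which solves the finite-type case of a problem of Richmond and Slofstra.

## 1. Introduction

All varieties are over $\mathbb C$.

### 1.1. Previous results

Mihai [M] proved that the Grassmannian of $k$-planes isotropic for a generic skew form on $\mathbb C^N$ has automorphism group $\mathrm{Sp}_N/\{\pm1\}$ when $2\le k\le N/2$. These are Schubert varieties of type C. The best related results known to us are the following.

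*Automorphisms.* Demazure [D] determined $\operatorname{Aut}(G/P)$. Pasquier [P] computed $\operatorname{Aut}^0$ for smooth horospherical varieties of Picard number one, which include Mihai's. Ghorpade and Kaipa [GK] treated Schubert divisors in Grassmannians. Kannan [K] proved that, for $G$ simply laced, $\operatorname{Aut}^0$ of a smooth Schubert variety in $G/B$ is a quotient of its stabiliser in $G$. His Lemmas 3.4 and 3.5 give the same conclusion for all Schubert varieties of simply laced groups. In the other types, [K] characterises when the stabiliser acts faithfully, and Kannan and Saha [KS] compute $\operatorname{Aut}^0$ for particular Schubert varieties.

*Isomorphisms.* Richmond and Slofstra [RS] classified Schubert varieties in full flag varieties, including Kac–Moody types. They left a combinatorial classification in $G/P$ as an open problem. It has been solved for Grassmannians [TX], for cominuscule flag varieties [RTX], and for minimal parabolics and surfaces [C]. Chen [C] also constructs isomorphisms by folding.

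### 1.2. Unfolding

Let $G$ be semisimple. Write $\mathfrak g=\tilde{\mathfrak g}^{\sigma}$, where $\tilde G$ is adjoint and simply laced and $\sigma$ is a diagram automorphism. Simply laced factors are left unchanged, and for the others we use
$$B_n\subset D_{n+1},\qquad C_n\subset A_{2n-1},\qquad F_4\subset E_6,\qquad G_2\subset D_4 .$$
Up to isogeny $G\subset\tilde G$, with compatible Borel subgroups $B\subset\tilde B$ and maximal tori $T\subset\tilde T$. Let $U$ be the unipotent radical of $B$, and $W$ the Weyl group of $G$.

A node $j$ of $\tilde G$ has Chevalley generators $e_j,f_j,h_j$, a simple root $\alpha_j$ and a reflection $s_j$. A node $i$ of $G$ is a $\sigma$-orbit of pairwise orthogonal nodes of $\tilde G$. For nonempty $J\subset i$ put
$$e_J=\sum_{j\in J}e_j,\qquad f_J=\sum_{j\in J}f_j,\qquad h_J=\sum_{j\in J}h_j,\qquad s_J=\prod_{j\in J}s_j .$$
Let $H_J$ be $\mathrm{SL}_2$, mapped to $\tilde G$ by this triple. The $e_i,f_i,h_i$ generate $\mathfrak g$, and the $s_i$ generate $W$.

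In each folded factor, the nodes moved by $\sigma$ form two or three *arms*. Choose one arm. Let $P\supset B$ be parabolic, and call $i$ *marked* if $f_i\notin\mathfrak p$. Mark a node $j$ of $\tilde G$ if its orbit is marked and $j$ is either fixed by $\sigma$ or on the chosen arm. Let $\lambda$ be the sum of the marked fundamental weights of $\tilde G$. The orbits of the highest weight line are
$$Y=G/P\ \subset\ \tilde Y=\tilde G/\tilde P\ \subset\ \mathbb P(V(\lambda)).$$
Put $L=\mathcal O(1)$. In type C this embedding forgets that a flag is isotropic.

Identify $\nu\in W\lambda$ with its weight line. These are the $T$-fixed points of $Y$. Put $C_\nu=B\nu$, $\tilde C_\nu=\tilde B\nu$ and $X_\nu=\overline{C_\nu}$. The stabiliser $\tilde{\mathfrak p}_\nu\subset\tilde{\mathfrak g}$ is the sum of $\tilde{\mathfrak t}$ and the root spaces $\tilde{\mathfrak g}_\beta$ with $\langle\nu,\beta^\vee\rangle\ge0$.

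Throughout, $X=X_\theta$, where $\theta=w\lambda$ and $w\in W$ has minimal length.

### 1.3. The graph

The **vertices** of $\Gamma(X)$ are the weights $v\lambda$ with $v\le w$. There is an **edge** $\mu\to s_i\mu$ whenever both ends are vertices and $\mu(h_i)>0$. Its **degree** is $\mu(h_i)$. Its **support** is $\{j\in i:\mu(h_j)>0\}$.

On the union of the supports, take the equivalence relation generated by lying in a common support. Its classes are the **colours**, and $D$ is the set of colours. The colour of an edge is the colour containing its support. If $G$ is simply laced, the colour of $\mu\to s_i\mu$ is just $i$.

An **isomorphism** $\Gamma(X)\to\Gamma(X')$ is an isomorphism of directed graphs that preserves degrees and the partition of the edges by colour. It may rename the colours.

### 1.4. Results

For a subspace $N\subset\tilde{\mathfrak g}$, let $\operatorname{core}(N)$ be the largest $B$-submodule of $N$.

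**Theorem A.** *Let $X$ be any Schubert variety in $G/P$.*

1. *$\operatorname{Aut}^0(X)$ is the image of the identity component of the stabiliser of $X$ in $\tilde G$, and*
$$\operatorname{Lie}\operatorname{Aut}(X)=\operatorname{core}(\mathfrak b+\tilde{\mathfrak p}_\theta)\,/\operatorname{core}(\tilde{\mathfrak p}_\theta).$$
2. *$\operatorname{Aut}^0(X)$ has a maximal torus $T_X=(\mathbb C^*)^D$, with coordinates $\alpha_J$. A Levi subgroup is generated by $T_X$ and the images of the $H_J$, for those colours $J$ such that $s_J$ permutes the vertices. The corresponding $\alpha_J$ are its simple roots.*
3. *$\operatorname{Aut}(X)\cong\operatorname{Aut}^0(X)\rtimes\operatorname{Aut}\Gamma(X)$. Moreover, $\operatorname{Aut}^0(X)$ is the kernel of the action on $H_*(X,\mathbb Z)$.*

**Theorem B.** *Two Schubert varieties $X\subset G/P$ and $X'\subset G'/P'$ are isomorphic if and only if $\Gamma(X)\cong\Gamma(X')$.*

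As noted above, the simply laced case of A(1) is essentially Kannan's. To our knowledge the other statements are new in this generality.

In Mihai's setting, the answer extends to all flag types and to skew forms of every rank.

**Corollary C.** *Let $\omega$ be a skew form of rank $2n>0$ on a space $E$ of dimension $2n+r$. Let $X$ be the variety of isotropic flags of dimensions $\mathbf d=(d_1<\dots<d_s)$, with $1\le d_1$ and $d_s\le n+r$. Exclude $\mathbf d=(1)$ and, if $r>0$, $\mathbf d=(n+r)$. Then*
$$\operatorname{Aut}(X)=\mathrm{Sp}(E,\omega)/\{\pm1\},$$
*with exactly one exception. For $(n,r,\mathbf d)=(1,2,(2))$, this group has index two in $\operatorname{Aut}(X)$.*

The excluded cases are a projective space and a Lagrangian Grassmannian. Mihai's theorem is the case $r\le1$, $s=1$.

**Corollary D.** *Suppose $G$ and $G'$ are simply laced. Then $X\cong X'$ if and only if there is an isomorphism of Dynkin diagrams $\operatorname{supp}w\to\operatorname{supp}w'$ that matches the marked nodes and sends $w$ to $w'$. For $X'=X$, these diagram isomorphisms form the component group of $\operatorname{Aut}(X)$.*

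### 1.5. Standard facts

We use the following published results.

* **(F1)** Schubert varieties are normal and have $H^1(\mathcal O)=0$ [BK, Ch. 3].
* **(F2)** Let $V$ be a simple $G$-module and $Z$ a reduced union of Schubert varieties in the closed orbit of $\mathbb P(V)$. Then $V^*\to H^0(Z,\mathcal O(1))$ is surjective. Scheme-theoretic intersections of such unions are reduced [R], [BK, Chs. 2–3].
* **(F3)** An extremal weight line lies in the linear span of a Schubert variety in $\mathbb P(V)$ only if it is a point of that variety [BGG, §2]. The same holds for unions, because extremal weights have multiplicity one.

We also record three elementary observations.

* **(O1)** For $\nu=v\lambda$ and a node $i$ of $G$, the numbers $\nu(h_j)$, $j\in i$, are all $\ge0$ or all $\le0$. Indeed, the coroots $v^{-1}h_j$ are $\sigma$-conjugate, so they have the same sign. Also, the vector field $e_j$ vanishes at $\nu$ exactly when $\nu(h_j)\ge0$, and $f_j$ vanishes there exactly when $\nu(h_j)\le0$.
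* **(O2)** We have $C_\nu=Y\cap\tilde C_\nu$, because the $C_\nu$ cover $Y$ and the $\tilde C_\nu$ are disjoint. Hence an element of $\tilde B$ that preserves a Schubert variety of $Y$ preserves each of its cells.
* **(O3)** For an edge $\mu\to\nu=s_i\mu$, we have $\dim X_\nu=\dim X_\mu+1$ and $X_\nu=P_iX_\mu$, where $P_i$ is the minimal parabolic. Every vertex is reached by a path from the unique source $\lambda$, and $\theta$ is the unique vertex farthest from $\lambda$.

## 2. Lifting vector fields

As in [K], we lift vector fields by proving that an $H^1$ vanishes. The new point is to do this for $\tilde{\mathfrak p}$, regarded as a $B$-module.

Write $\Sigma_w=\overline{BwB}/B$, and let $\mathcal L(N)$ be the bundle $G\times^BN$ associated with a $B$-module $N$. The next lemma belongs to the theory of $B$-modules in [vdK]. We include a proof.

**Lemma 1.** *Let $V$ be a simple $G$-module and $M\subset V$ a $B$-submodule generated by extremal weight vectors. Let $M^\perp\subset V^*$ be its annihilator. For $w\in W$, let $M_w$ be the span of $\overline{BwB}\cdot M$.*

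(a) *$H^1(\Sigma_w,\mathcal L(M^\perp))=0$.*

(b) *Every extremal weight line in $M_w$ lies in $vM$ for some $v\le w$.*

*Proof.* The module $M$ is the span of a union $Z$ of Schubert varieties. By (F2), $M^*=H^0(Z,\mathcal O(1))$.

We first show that $m:P_i\times^BZ\to P_iZ$ has connected fibres. By equivariance it suffices to consider the fibre over a $T$-fixed point $z$. This is a nonempty closed $T$-stable subset of $P_i/B=\mathbb P^1$. If it contains both fixed points, then $z,s_iz\in Z$. In that case $P_iz\subset Z$, and the fibre is all of $\mathbb P^1$. Otherwise the fibre is a point.

For each component $Z_a$ of $Z$, a section of $m^*\mathcal O(1)$ therefore descends to the normal variety $P_iZ_a$. These sections agree pointwise on overlaps, so they glue by (F2). Thus
$$H^0(P_i/B,\mathcal L(M^*))=H^0(P_iZ,\mathcal O(1))=M_{s_i}^*.$$
If $w=s_iw_1>w_1$, then $P_i\times^B\Sigma_{w_1}\to\Sigma_w$ is birational with normal target. Induction on length gives $H^0(\Sigma_w,\mathcal L(M^*))=M_w^*$, and $V^*$ surjects onto this space. The bundle $\mathcal L(V^*)$ is trivial, so (F1) and the sequence $0\to M^\perp\to V^*\to M^*\to0$ give (a).

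By (F3), an extremal line in $M_w$ is a $T$-fixed point of $\overline{BwB}\cdot Z$. By Borel's fixed point theorem it is the image of a $T$-fixed point of $\overline{BwB}\times^BZ$. Such a point is $[v,z]$ with $v\le w$ and $z\in Z$. This proves (b). ∎

With respect to the Killing form of $\tilde{\mathfrak g}$, put $\mathfrak m=\mathfrak g^\perp$, and let $\tilde{\mathfrak n}=\tilde{\mathfrak p}^\perp$ be the nilradical of $\tilde{\mathfrak p}$.

For a factor of type B, C or F, the module $\mathfrak m$ is simple, and its highest weight is the highest short root. For $G_2$, it is the sum of two copies of that module. We take these to be the eigenspaces of the diagram involution $\iota$ fixing the chosen arm.

Together with the simple factors of $\mathfrak g$, this gives an orthogonal decomposition $\tilde{\mathfrak g}=\bigoplus V_k$ into simple $G$-modules. If $V_k\subset\mathfrak m$, every nonzero weight of $V_k$ is extremal.

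**Lemma 2.** *Each of $\tilde{\mathfrak n}\cap\mathfrak m$, $\operatorname{pr}_{\mathfrak m}\tilde{\mathfrak n}$ and $\tilde{\mathfrak n}\cap\mathfrak g$ has the form $\bigoplus M_k$, where $M_k\subset V_k$ is a $B$-submodule generated by extremal weight vectors.*

*Proof.* We may assume $G$ is simple. The first two modules have no zero weight, and in type $G_2$ they are $\iota$-stable. This proves the claim for them.

The third module is a sum of positive root spaces, and long roots are extremal. Suppose $\beta$ is a short root with $\mathfrak g_\beta\subset\tilde{\mathfrak n}$. The roots of $\tilde{\mathfrak g}$ restricting to $\beta$ form one $\sigma$-orbit, and a generator of $\mathfrak g_\beta$ has a nonzero component in each of their root spaces. So all of them are roots of $\tilde{\mathfrak n}$. Choose one, $\tilde\beta$.

If the support of $\tilde\beta$ contains a marked $\sigma$-fixed node, let $\tilde\gamma$ be that simple root.

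Otherwise, the support contains a $\sigma$-translate of a marked node in every arm. Let $j$ be the marked node of the chosen arm nearest to the fixed nodes. The support is connected, so it contains the smallest connected $\sigma$-stable subdiagram containing $j$. Let $\tilde\gamma$ be the sum of the simple roots of this subdiagram.

In both cases $\tilde\gamma\le\tilde\beta$ is a $\sigma$-fixed root of $\tilde{\mathfrak n}$. It restricts to a long root $\gamma\le\beta$ with $\mathfrak g_\gamma\subset\tilde{\mathfrak n}$. Comparable positive roots are joined by a chain of roots whose successive differences are simple. Hence $\mathfrak g_\beta$ lies in the $B$-module generated by $\mathfrak g_\gamma$. ∎

Let $\mathfrak s$ be the Lie algebra of the stabiliser of $X$ in $\tilde G$. It consists of the $\xi\in\tilde{\mathfrak g}$ that are tangent to $C_\theta$ at all its points.

**Proof of Theorem A(1).** Consider the exact sequence of $B$-modules
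$$0\to\tilde{\mathfrak p}\cap\mathfrak m\to\tilde{\mathfrak p}\to\operatorname{pr}_{\mathfrak g}\tilde{\mathfrak p}\to0 .$$
The left term is the annihilator of $\operatorname{pr}_{\mathfrak m}\tilde{\mathfrak n}$ in $\mathfrak m$. The right term is the annihilator of $\tilde{\mathfrak n}\cap\mathfrak g$ in $\mathfrak g$. Lemmas 1 and 2 give $H^1(\Sigma_w,\mathcal L(\tilde{\mathfrak p}))=0$. Hence $\tilde{\mathfrak g}$ surjects onto $H^0(\Sigma_w,\mathcal L(\tilde{\mathfrak g}/\tilde{\mathfrak p}))$.

The bundle $\mathcal L(\tilde{\mathfrak g}/\tilde{\mathfrak p})$ is the pullback of the tangent bundle $\mathcal T_{\tilde Y}$ along the surjection $\Sigma_w\to X$. Pullback is injective on sections, so
$$\tilde{\mathfrak g}\longrightarrow H^0(X,\mathcal T_{\tilde Y}|_X)$$
is surjective. The target contains $\operatorname{Lie}\operatorname{Aut}(X)=H^0(X,\mathcal T_X)$, whose preimage is $\mathfrak s$. This proves the first assertion.

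For $b\in B$, an element $\xi$ is tangent to $C_\theta$ at $b\theta$ if and only if $\operatorname{Ad}(b^{-1})\xi\in\mathfrak b+\tilde{\mathfrak p}_\theta$. It vanishes there if and only if $\operatorname{Ad}(b^{-1})\xi\in\tilde{\mathfrak p}_\theta$. This gives the formula. ∎

## 3. The meaning of the colours

**Lemma 3.** *Let $\xi\in\tilde{\mathfrak g}$ be a $T$-eigenvector of nonzero weight that is everywhere tangent to $\tilde C_\theta$. Then $\xi\in\mathfrak s$ if and only if $\xi$ is tangent to $Y$ at every vertex.*

*Proof.* Necessity is clear. For sufficiency, write $\tilde{\mathfrak n}\cap\mathfrak m=\bigoplus M_k$ as in Lemma 2. For $g\in G$, the field $\xi$ is tangent to $Y$ at $g\lambda$ if and only if $\xi\in\mathfrak g+\operatorname{Ad}(g)\tilde{\mathfrak p}$. Equivalently, $\xi\perp gM_k$ for all $k$.

By hypothesis, $\xi\perp vM_k$ for all $v\le w$. If $\xi$ paired nontrivially with $(M_k)_w$, it would do so on a weight space of nonzero weight. That space is an extremal line, which contradicts Lemma 1(b). So $\xi$ is tangent to $Y$ along all of $X$.

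The $T$-weights of $T_\theta\tilde C_\theta$ are positive, and $T_\theta C_\theta$ is the sum of the positive weight spaces of $T_\theta Y$. Thus $T_\theta Y\cap T_\theta\tilde C_\theta=T_\theta C_\theta$. By $B$-equivariance the same holds at every point of $C_\theta$. Hence $\xi\in\mathfrak s$. ∎

**Lemma 4.**

(a) *$\sum_{j\in i}c_je_j\in\mathfrak s$ if and only if $j\mapsto c_j$ is constant on each colour contained in $i$.*

(b) *For a colour $J$, we have $f_J\in\mathfrak s$ if and only if $s_J$ permutes the vertices.*

(c) *If $j$ belongs to no colour, then $e_j$ and the $j$-th fundamental coweight act trivially on $X$.*

*Proof.* (a) By (O1), the field vanishes at a vertex $\nu$ unless $\nu$ is the head of an edge $s_i\nu\to\nu$. At such a head, the $e_j$ with $j$ in the support have independent values, and the other $e_j$, $j\in i$, vanish. The $\alpha_i$-weight space of $T_\nu Y$ is spanned by the value of $e_i$. So the field is tangent to $Y$ at $\nu$ exactly when $c$ is constant on the support. Apply Lemma 3.

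(b) If $f_J\in\mathfrak s$, then $H_J$ preserves $X$ by (a). So $s_J$ permutes the vertices.

Conversely, suppose $s_J$ permutes the vertices, where $J\subset i$. Let $\kappa$ be a vertex. If $\kappa(h_j)\le0$ for all $j\in J$, then $f_J$ vanishes at $\kappa$. Otherwise, (O1) applied to $\kappa$ and $s_J\kappa$ gives $\kappa(h_j)=0$ for $j\in i\setminus J$. Then $f_J$ and $f_i$ agree at $\kappa$, and $\kappa\to s_J\kappa$ is an edge.

In both cases $f_J$ is tangent to $Y$ at $\kappa$. The second case cannot occur for $\kappa=\theta$, so $H_J$ preserves the closure of $\tilde C_\theta$. Apply Lemma 3.

(c) Summing along a path from $\lambda$ to $\theta$ shows that $\alpha_j$ does not occur in $\lambda-\theta$. Consider the sum of the weight spaces $V(\lambda)_\nu$ for which $\alpha_j$ does not occur in $\lambda-\nu$. It is $\tilde B$-stable, so its projectivisation contains $X$. On this space $e_j$ is zero and the coweight is scalar. ∎

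In particular, $e_i=\sum_{J\in D,\,J\subset i}e_J$ as vector fields on $X$. By (O2), the cells of $X$ are exactly the orbits of the group generated by the $\exp(\mathbb Ce_J)$, $J\in D$.

Let $T_X\subset\tilde T$ consist of the $t$ for which $j\mapsto\alpha_j(t)$ is constant on each colour and equals $1$ outside the colours. Write $\alpha_J(t)$ for its value on $J$. Then $T_X=(\mathbb C^*)^D$. Put $A=\operatorname{Aut}^0(X)$ and $\mathfrak a=\operatorname{Lie}A$.

**Lemma 5.**

(a) *The field $e_J$ is nonzero at a vertex $\nu$ exactly when $\nu$ is the head of an edge $\mu\to\nu$ of colour $J$. The closure of $\exp(\mathbb Ce_J)\nu$ is then a $\mathbb P^1$ joining $\nu$ to $\mu$. Its $L$-degree is the degree of the edge.*

(b) *$T_X$ acts faithfully on $X$, and its image contains the image of $T$. Its fixed points are the vertices.*

(c) *The $T$-invariant part of $\mathfrak a$ is $\operatorname{Lie}T_X$. The $T$-weight space $\mathfrak a_{\alpha_i}$ has basis $\{e_J:J\in D,\ J\subset i\}$. Hence $T_X$ is a maximal torus of $A$, and its $\alpha_J$-weight space in $\mathfrak a$ is $\mathbb Ce_J$.*

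(d) *Two cocharacters of $T_X$ are equal if they have lifts to $L$ with the same weights at all vertices.*

*Proof.* (a) The first assertion follows from (O1). At the head $\nu$, we have $\exp(ze_J)\nu=\exp(ze_i)\nu$, where $J\subset i$. The closure is the rational normal curve $H_i\nu$, of degree $\mu(h_i)$.

(b) For $t\in T_X$, Lemma 4(a) gives $\operatorname{Ad}(t)e_i\in\mathfrak s$ for all $i$. Thus $tUt^{-1}$ preserves $X$, and $tC_\theta=tUt^{-1}\theta\subset X$. The action is faithful because $T_X$ acts through $\alpha_J$ on an edge curve of colour $J$. Lemma 4(c) shows that its image contains that of $T$. The claim about fixed points follows, since $T_X\subset\tilde T$.

(c) Use the surjection $\mathfrak s\to\mathfrak a$. The $T$-weight spaces of $\tilde{\mathfrak g}$ of weights $0$ and $\alpha_i$ are $\tilde{\mathfrak t}$ and $\bigoplus_{j\in i}\mathbb Ce_j$. If $h\in\mathfrak s\cap\tilde{\mathfrak t}$, then $[h,e_i]\in\mathfrak s$ for all $i$. By Lemma 4(a),
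$$j\mapsto\alpha_j(h)\ \text{ is constant on each colour.}\tag{1}$$
Both descriptions now follow from Lemma 4(a) and (c). The $e_J$ are independent because they are nonzero and have distinct $T_X$-weights.

(d) On an edge curve of colour $J$ and degree $d$, the weights of $L$ at the two ends differ by $d\alpha_J$. So these weights determine the pairing of a cocharacter with every $\alpha_J$. ∎

Since $H^1(X,\mathcal O)=0$ and $X$ is paved by cells, a line bundle on $X$ is determined by its degrees on the Schubert curves. These are the curves of the edges leaving $\lambda$. Hence
$$L|_X\text{ is the unique line bundle of degree one on all these curves.}\tag{2}$$

## 4. The Levi subgroup and pinned isomorphisms

Choose a Borel subgroup $B_A\subset A$ containing the image of the identity component of $\operatorname{Stab}_{\tilde B}(X)$. It contains the images of $B$, of $T_X$, and of all $\exp(\mathbb Ce_J)$.

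**Lemma 6.** *The $B_A$-orbits in $X$ are the cells $C_\nu$. The $T_X$-weights of the spaces $T_\nu C_\nu$ generate the free monoid $\Lambda=\bigoplus_{J\in D}\mathbb N\alpha_J$.*

*Proof.* Each orbit is a union of cells, so it suffices to show that it contains only one vertex. Suppose $\nu$ and $b\nu$ are vertices, with $b\in B_A$. Then $T_X$ and $b^{-1}T_Xb$ are maximal tori of the stabiliser of $\nu$ in $B_A$. After multiplying $b$ on the right by an element of this stabiliser, we may assume that $b$ normalises $T_X$.

The normaliser of a maximal torus in a connected solvable group is connected. It therefore acts trivially on the finite set of vertices. So $b\nu=\nu$.

The weights of $T_\nu C_\nu\subset T_\nu\tilde C_\nu$ are restrictions of positive roots, so they lie in $\Lambda$. Every $\alpha_J$ occurs, by Lemma 5(a). ∎

**Proof of Theorem A(2).** Let $R\supset T_X$ be a Levi subgroup of $A$. Let $a$ be a simple root of $R$ for $B_A\cap R$, and let $n\in R$ represent the reflection $s_a$. The element $n$ permutes the vertices.

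The root vector of $a$ is nonzero at some vertex. Otherwise its conjugate by $n$ would also vanish at all vertices. The corresponding $\mathrm{SL}_2$ would then fix the vertices and act trivially on the fibres of $L$ over them. Its coroot would be trivial by Lemma 5(d), which is absurd. Lemma 6 now gives $a\in\Lambda$.

Suppose $a\ne\alpha_J$ for all $J$. Then each $\operatorname{Ad}(n)e_J$ lies in $\operatorname{Lie}B_A$ and is nonzero at some vertex. So $s_a\alpha_J\in\Lambda$ for all $J$, and $-a=s_aa\in\Lambda$. This is a contradiction. Every simple root of $R$ is therefore some $\alpha_J$.

A vector of weight $-\alpha_J$ in $\mathfrak a$ lifts to an element $\sum_{j\in J}c_jf_j\in\mathfrak s$. Its bracket with $e_J$ shows that $\sum c_jh_j\in\mathfrak s$, so $c$ is constant by (1). It follows that $\alpha_J$ is a root of $R$ exactly when $f_J\in\mathfrak s$, and then the root spaces for $\pm\alpha_J$ are $\mathbb Ce_J$ and $\mathbb Cf_J$. Such a root is simple, because the $\alpha_J$ are linearly independent. Lemma 4(b) completes the proof. ∎

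Let $X'$ be a second Schubert variety, possibly for another group. We use primes for its data. Call an isomorphism $\varphi:X\to X'$ **pinned** if, for some identification $D=D'$, it is $(\mathbb C^*)^D$-equivariant and $\varphi_*e_J=e'_J$ for all $J$.

**Proposition 7.** *Every isomorphism $X\to X'$ becomes pinned after composition with an element of $\operatorname{Aut}^0(X')$. A pinned isomorphism induces an isomorphism $\psi:\Gamma(X)\to\Gamma(X')$, maps $C_\nu$ onto $C'_{\psi\nu}$, and is determined by $\psi$.*

*Proof.* By conjugacy of Borel subgroups and maximal tori, we may assume that $\varphi$ carries $(B_A,T_X)$ to $(B_{A'},T_{X'})$. By Lemma 6 it identifies $\Lambda$ with $\Lambda'$. It therefore identifies their bases, giving $D=D'$. By Lemma 5(c), $\varphi_*e_J=c_Je'_J$ with $c_J\neq0$. Composing with an element of $T_{X'}$ makes every $c_J$ equal to $1$.

A pinned isomorphism preserves vertices. By Lemma 5(a) it preserves directed edges, edge curves and colours. By (2) it identifies $L$ with $L'$, so it preserves degrees.

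Finally, $C_\nu$ is the orbit of $\nu$ under the group generated by the $\exp(\mathbb Ce_J)$. So $\varphi$ maps it onto $C'_{\psi\nu}$, and this map is determined by $\psi$. ∎

## 5. Constructing isomorphisms

**Proposition 8.** *Every isomorphism $\psi:\Gamma(X)\to\Gamma(X')$ is induced by a pinned isomorphism.*

*Proof.* Use $\psi$ to identify $D=D'$, and put $\mathbb T=T_X=T_{X'}$. For each vertex $\nu$, the torus $\mathbb T$ and the fields $e_J$ preserve $X_\nu$.

The variety $X_\nu$ has its own colours $K$. Each lies in a unique $J\in D$, and $e_J=\sum_{K\subset J}e_K$ on $X_\nu$. The image of $\mathbb T$ in $\operatorname{Aut}(X_\nu)$ lies between the image of $T$ and $T_{X_\nu}$. So Lemma 5(c), applied to $X_\nu$, gives:

> $(*)$ The connected centraliser of $\mathbb T$ in $\operatorname{Aut}(X_\nu)$ is $T_{X_\nu}$. The $\mathbb T$-weight space of weight $\alpha_J$ in $\operatorname{Lie}\operatorname{Aut}(X_\nu)$ has basis $\{e_K:K\subset J\}$.

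We prove the following by induction on $\dim X_\nu$.

> There is a $\mathbb T$-equivariant isomorphism $\varphi_\nu:X_\nu\to X'_{\psi\nu}$ that agrees with $\psi$ on vertices and carries $e_J$ to $e'_J$ for all $J\in D$.

The case $\nu=\theta$ is the proposition, and the case $\nu=\lambda$ is trivial. For any other $\nu$, choose an edge $\mu\to\nu=s_i\mu$, of colour $J\subset i$. Let $H=\mathrm{SL}_2$ act on $\tilde Y$ as $H_J$ and on $\tilde Y'$ as $H'_J$. Let $H_+$ be its upper triangular subgroup.

*Step 1: $H$ preserves $X_\nu$, $H_+$ preserves $X_\mu$, and the map*
$$m:Z=H\times^{H_+}X_\mu\to X_\nu$$
*is birational.*

The stabiliser of $X_\nu$ in $\tilde{\mathfrak g}$ is $\mathbb T$-stable and contains $f_i$. It therefore contains $f_J$, which is the component of $f_i$ of weight $-\alpha_J$. So $H$ preserves $X_\nu$. By (O2), $H_+$ preserves $C_\mu$.

The positive simple root subgroups indexed by $J$ fix $\mu$. Also, $s_J$ normalises the unipotent radical of the standard parabolic of $\tilde G$ with Levi nodes $J$. Hence $s_J\tilde C_\mu\subset\tilde C_\nu$.

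By the Bruhat decomposition of $H$, we get $gC_\mu\cap C_\mu=\emptyset$ for $g\in H\setminus H_+$. Thus $m$ is injective on the dense open set $H\times^{H_+}C_\mu$. Since $\dim Z=\dim X_\nu$, it is birational. The same argument applies to $m':Z'\to X'_{\psi\nu}$.

*Step 2: $\varphi_\mu$ is $H_+$-equivariant and identifies the $H_+$-linearised bundles $L$ and $L'$.*

Let $\kappa$ be a vertex of $X_\mu$. Then $s_i\kappa$ is a vertex of $X$. Therefore
$$\kappa(h_J)=\begin{cases}d&\text{if $\kappa$ is the tail of an edge of $\Gamma(X)$ of colour $J$ and degree $d$,}\\-d&\text{if $\kappa$ is the head of such an edge,}\\0&\text{otherwise.}\end{cases}$$
In the first two cases, $s_J\kappa$ is the other end of that edge. In the last case, $H$ fixes $\kappa$. The same description applies to $\psi\kappa\in X'_{\psi\mu}$. Hence
$$\kappa(h_J)=(\psi\kappa)(h'_J),\qquad\psi(s_J\kappa)=s'_J\psi\kappa .\tag{3}$$

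The map $\varphi_\mu$ preserves edge curves, so $\varphi_\mu^*L'\cong L$ by (2). The diagonal torus of $H$ acts on $X_\mu$ in two ways: directly, and by transport through $\varphi_\mu$. Both actions commute with $\mathbb T$, so by $(*)$ both are cocharacters of $T_{X_\mu}$. They coincide by (3) and Lemma 5(d).

Since $\varphi_\mu$ also carries $e_J$ to $e'_J$, it is $H_+$-equivariant. The two linearisations of $L|_{X_\mu}$ differ by a character of $H_+$, and this character is trivial by (3).

*Step 3: extension to $X_\nu$.*

Step 2 gives an $H$-equivariant isomorphism $(Z,m^*L)\cong(Z',m'^*L')$. By Step 1 and normality,
$$X_\nu=\operatorname{Proj}\bigoplus_{q\ge0}H^0(Z,m^*L^q),$$
and likewise for $X'_{\psi\nu}$. We obtain an isomorphism $\varphi:X_\nu\to X'_{\psi\nu}$ with
$$\varphi(gx)=g\,\varphi_\mu(x)\qquad(g\in H,\ x\in X_\mu).$$
On both sides $\mathbb T$ acts on $H$ by conjugation through the same character $\alpha_J$. So $\varphi$ is $\mathbb T$-equivariant.

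The $H$-orbit of a vertex of $X_\nu$ is a point or an edge curve. It meets $X_\mu$ in a nonempty closed $H_+$-stable set, which must contain a vertex. Thus every vertex of $X_\nu$ is $\kappa$ or $s_J\kappa$ for a vertex $\kappa$ of $X_\mu$. By (3), $\varphi$ agrees with $\psi$ on vertices.

*Step 4: rescaling.*

By $(*)$, $\varphi$ conjugates $T_{X_\nu}$ onto $T_{X'_{\psi\nu}}$. Fix any $J_1\in D$. In the $\mathbb T$-weight space of weight $\alpha_{J_1}$, the eigenlines of $T_{X_\nu}$ are exactly the lines $\mathbb Ce_K$ with $K\subset J_1$. Hence $\varphi_*e_K=c_Ke'_{K'}$ with $c_K\ne0$, where $K\mapsto K'$ matches the colours inside $J_1$ on the two sides.

Compose $\varphi$ with the element of $T_{X'_{\psi\nu}}$ that makes every $c_K$ equal to $1$. This element fixes the vertices and commutes with $\mathbb T$. The composite is the required $\varphi_\nu$. ∎

**Proof of Theorems A(3) and B.** Theorem B follows from Propositions 7 and 8.

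For $X'=X$, the same propositions show that the pinned automorphisms form a subgroup $\Pi\cong\operatorname{Aut}\Gamma(X)$, and that $\operatorname{Aut}(X)=A\,\Pi$. The classes $[X_\nu]$ form a basis of $H_*(X,\mathbb Z)$, and $\Pi$ permutes them faithfully. The connected group $A$ acts trivially on homology. Hence $A\cap\Pi=1$, and $A$ is the kernel of the action on homology. ∎

## 6. Applications and examples

**Proof of Corollary C.** Put $m=n+r$. Realise $E$ as $F^\perp$ in a symplectic space $\hat E$ of dimension $2m$, where $F$ is the $B$-stable isotropic subspace of dimension $r$.

Every isotropic flag of $E$ lies in a maximal isotropic subspace. These subspaces have dimension $m$ and are parametrised by the Lagrangian Grassmannian of $E/F$. Thus $X$ is the image of a flag bundle over that Grassmannian, so it is irreducible. It is also closed and $B$-stable, so it is a Schubert variety of type $C_m$. Here $\tilde G=\mathrm{PGL}(\hat E)$.

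Suppose $g\in\mathrm{GL}(\hat E)$ preserves $X$. Then it preserves $E$. Since $d_s\ge2$, it also preserves orthogonality in $E$. As in [M], $\omega$ is an irreducible polynomial on $E\times E$, so $g|_E$ multiplies $\omega$ by a scalar. Hence $g|_E\in\mathbb C^*\cdot\mathrm{Sp}(E,\omega)$.

The group $\mathrm{Sp}(E,\omega)=(\mathrm{GL}_r\times\mathrm{Sp}_{2n})\ltimes\operatorname{Hom}(E/F,F)$ is connected. By our exclusions, every line of $E$ is an intersection of isotropic $d_1$-planes. So only $\pm1$ act trivially on $X$. Theorem A(1) gives $\operatorname{Aut}^0(X)=\mathrm{Sp}(E,\omega)/\{\pm1\}$.

This group has rank $m$, and $T$ acts on $X$ with finite kernel. So each node of $C_m$ contains exactly one colour, and the $\alpha_J$ are the simple roots $\alpha_1,\dots,\alpha_m$, with $\alpha_m$ long. A pinned automorphism permutes them and preserves the set of nonzero weights of $\mathfrak{sp}(E,\omega)$. These weights are

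* the roots of $\mathrm{Sp}_{2n}$ in $\varepsilon_{r+1},\dots,\varepsilon_m$;
* $\varepsilon_a-\varepsilon_b$ for distinct $a,b\le r$;
* $\varepsilon_a\pm\varepsilon_b$ for $a\le r<b$.

In particular, $\alpha_a+\alpha_b$ is a weight exactly when $|a-b|=1$. A nontrivial pinned automorphism must therefore act by the reversal $a\mapsto m+1-a$.

If $n\ge2$, then $2\alpha_{m-1}+\alpha_m$ is a weight and $2\alpha_2+\alpha_1$ is not. So reversal is impossible.

If $n=1$, then $r\ge1$, and $-\alpha_a$ is a weight exactly when $a\ne r$. Reversal must fix $r$, so $r=2$ and $m=3$. It must also preserve the colours of the edges leaving $\lambda$. So $\mathbf d$ is $(2)$, $(1,3)$ or $(1,2,3)$.

In the last two cases, there is a path from $\lambda$ with successive colours $1,2$. There is none with colours $3,2$, because the $3$-plane of the flag $s_2s_3\lambda$ is not contained in $E$. So reversal is again impossible.

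For $\mathbf d=(2)$, the variety $X$ is the quadric cone over $\mathbb P^1\times\mathbb P^1$. Exchanging its two families of planes gives the extra component. ∎

**Proof of Corollary D.** The colours are the nodes of $\operatorname{supp}w$. We claim that two of them, $i$ and $j$, are adjacent if and only if $[e_i,e_j]\ne0$ on $X$.

If they are not adjacent, the bracket is zero. Suppose they are adjacent. After exchanging them if necessary, some path from $\lambda$ to $\theta$ has an $i$-edge with head $\kappa$ before a $j$-edge with head $\nu$. Since $\kappa\in X_\nu=P_jX_\nu$, the weight $s_j\kappa$ is a vertex. We have $(s_j\kappa)(h_i+h_j)=\kappa(h_i)<0$. So $[e_i,e_j]$ is nonzero at this vertex, proving the claim.

A pinned isomorphism therefore induces an isomorphism of the support diagrams. It preserves the marked nodes, which are the colours of the edges leaving $\lambda$. It sends $w$ to $w'$, because paths from $\lambda$ to $\theta$ spell reduced words.

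Conversely, such a diagram isomorphism induces an isomorphism of graphs, and the two constructions are inverse. Apply Theorems A(3) and B. ∎

In particular, Chen's conjecture [C], that isomorphic Schubert varieties with supports of equal size are Cartan equivalent, holds for simply laced groups.

**Example 1.** For $\mathbb P^3=C_2/P_1$, the graph is a path given by $s_1,s_2,s_1$, with all degrees one. The supports in $A_3$ are $\{1\},\{2\},\{3\}$. There are thus three colours, and the graph agrees with that of $A_3/P_1$. This is the isomorphism used in [RS] to show that their criterion does not extend to $G/P$.

Similarly, the quadric $Q^5$ has the same graph in types $G_2$ and $B_3$. It is a path with colours $a,b,c,b,a$ and degrees $1,1,2,1,1$.

**Example 2.** The unfolding is needed even when $\operatorname{Aut}(G/P)$ is just the adjoint group of $G$. Let $\omega=\sum_{a=1}^mx_a\wedge y_a$ with $m\ge3$. In the Grassmannian of isotropic planes, let $X$ be the Schubert divisor on which $\eta=y_1\wedge y_2$ vanishes.

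The substitution $x_1\mapsto x_1+ty_2$ fixes $\eta$ and sends $\omega$ to $\omega-t\eta$. It therefore preserves $X$. Only scalar matrices act trivially on $X$, so for $t\ne0$ this automorphism does not come from $\mathrm{Sp}_{2m}$.

The same substitution works for the Schubert divisor $\{\eta|_{V_2}=0\}$ in $\mathrm{Sp}_4/B$. Thus Kannan's surjectivity theorem does not extend to all Schubert varieties of type C, and $\tilde G$ cannot be replaced by $G$ in Theorem A(1).
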